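\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{B}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ep}[1]{\mathrm{e}^{#1}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}

\title{Weyl's law for non-self-adjoint operators on domains of generic shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Second order elliptic operators with complex, periodic coefficients describe
crystals with gain and loss. Their Dirichlet eigenvalues in a large sample
need not be distributed like the Bloch eigenvalues, even if the coefficients
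are constant. For reciprocal operators in any dimension $d\ge2$ we show that
the two distributions agree for almost every smooth shape of the sample. In
particular, a strongly elliptic second order operator with constant complex
coefficients obeys Weyl's law in the complex plane on almost every smooth
domain. The operator itself is not perturbed.
\end{abstract}

\section{Introduction}
The density of states of a crystal may be defined in two ways. One counts the
Bloch eigenvalues of the infinite medium, the other the Dirichlet eigenvalues
of a sample $L\Omega$ of shape $\Omega$ and size $L\to\infty$. For self-adjoint
operators the outcome is the same, whatever the shape. If the coefficients are
constant, this fact is, after rescaling, Weyl's law for the large eigenvalues
on $\Omega$.

Without self-adjointness the two counts may differ to leading order. For
elliptic operators far from self-adjoint ones the general theory gives only the
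order of magnitude of the eigenvalues \cite{AM, ADF}, and Weyl's law can fail
\cite{Se, MS}. For non-Hermitian crystals in dimension $d\ge2$ the spectrum
may depend on the shape of the sample. This is known as the geometry-dependent
skin effect \cite{ZYF}. It occurs even if the operator is reciprocal, i.e.,
equal to its transpose. An example on the disc is given in
Section~\ref{section:3}.

Such shapes are nevertheless expected to be exceptional. Wang, Song and Wang
\cite{WSW} (see also \cite{GFHW, PIBB}) proposed, on numerical and heuristic
grounds and in the setting of lattice models, that all generic shapes have the
same density of states. For reciprocal systems their formula reduces to the
Bloch density of states. On the rigorous side, Weyl's law has been recovered
by adding noise to the operator. This line of work was begun by Hager
\cite{Ha} and continued in \cite{HS, Sj1, Sj2}; see \cite{Be} for a recent
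contribution. The result closest to ours is that of Bordeaux Montrieux and
Sj\"ostrand \cite{BS}: On a closed manifold, a reciprocal elliptic operator
whose symbol omits a ray obeys Weyl's law almost surely, once a random
potential is added. In these works the randomness acts throughout the volume.

Here we leave the operator as it is, and prove the statement about generic
shapes for reciprocal, periodic operators of second order in the continuum.
The shape is drawn at random once, independently of $L$. It may be an
arbitrarily small deformation of any given smooth shape, and the deformation
may be taken from any Gevrey class of order larger than $1$. We are not aware
of an earlier result in which Weyl's law in the complex plane follows from
genericity of the domain alone. Lattice models and non-reciprocal operators
with variable coefficients are not covered.

The proof passes from eigenvalues to singular values, as in \cite{Gi, HS}.
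From Sj\"ostrand \cite{Sj1, Sj2} we take the idea of using reciprocity and
point perturbations in order to lift the small singular values, a fixed
fraction at a time. What has to be added is that this can be done from the
boundary. The reason is that, in a periodic medium, an approximate
eigenfunction is controlled by its boundary data with only a polynomial loss.

Section~\ref{section:2} contains the statements, the main one being
Theorem~\ref{thm:2}. In Section~\ref{section:3} we introduce the determinant by
which eigenvalues are counted. The proofs follow in Section~\ref{section:4},
except for a version of Hadamard's variational formula, which is derived in an
appendix.

\section{Main results}\label{section:2}
Let $d\ge2$. The operator is
\begin{equation}\label{eq:P}
P=-\nabla\cdot a(x)\nabla+V(x)\,,\qquad(x\in\R^d)\,,
\end{equation}
where $a(x)\in M_d(\C)$ and $V(x)\in\C$ are smooth and $\Z^d$-periodic. We
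assume reciprocity and strong ellipticity,
\begin{equation}\label{eq:hyp}
a(x)^T=a(x)\,,\qquad \re a(x)>0\,.
\end{equation}
A constant added to $V$ only shifts the spectrum, so we also let $\re V\ge1$.
For an open set $D\subset\R^d$ the bilinear form
\begin{equation*}
b_D(u,v)=\int_D(\nabla v\cdot a\nabla u+Vuv)\,dx
\end{equation*}
is then symmetric and satisfies $\re b_D(u,\bar u)\ge c\|u\|_{H^1}^2$. (The dot
never involves a complex conjugation.) Its restriction to $H^1_0(D)$ defines
the Dirichlet realization $P_D$ on $L^2(D)$. The inverse $K_D=P_D^{-1}$ is
compact if $D$ is bounded.

The infinite crystal is described by the operators
$P(k)=\ep{-\I k\cdot x}P\ep{\I k\cdot x}$ on $L^2(\T^d)$, where
$\T^d=\R^d/\Z^d$. Let $dk$ be Lebesgue measure on $\BZ=[-\pi,\pi]^d$,
normalized to mass $1$. The Bloch density of states is the measure on $\C$
\begin{equation}\label{eq:nu}
\nu=\int_\BZ\sum_{\lambda\in\sigma(P(k))}\delta_\lambda\,dk\,.
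\end{equation}
Eigenvalues are always repeated according to algebraic multiplicity.

We next say what is meant by almost every shape. Let $\Omega_0$ be any bounded
domain with smooth boundary, placed so that
$\overline{\Omega}_0\subset(0,\ell)^d$ for some $\ell$. Let $(e_j)$ be the real
trigonometric basis of $\ell\Z^d$-periodic vector fields: Each $e_j$ is a
coordinate vector times the cosine or the sine of $2\pi m_j\cdot x/\ell$, with
$m_j\in\Z^d$. We fix amplitudes $c_j$ such that, for some $c>0$, some
$0<\gamma<1$ and all $r$,
\begin{equation}\label{eq:cj}
\sum_jc_j\sup_x\|\nabla e_j(x)\|\le\frac12\,,\qquad
\sum_jc_j(1+|m_j|)^r<\infty\,,\qquad c_j\ge c\,\ep{-|m_j|^\gamma}\,.
\end{equation}
For instance, $c_j=c\,\ep{-|m_j|^\gamma}$ will do for all small $c$. Given
independent random variables $\omega_j$, uniformly distributed in $[-1,1]$, we
set
\begin{equation}\label{eq:shape}
\Phi_\omega(x)=x+\sum_jc_j\omega_je_j(x)\,,\qquad
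\Omega_\omega=\Phi_\omega(\Omega_0)\,.
\end{equation}
By (\ref{eq:cj}), $\Phi_\omega$ is a diffeomorphism of $\R^d$, and the
derivatives of $\Phi_\omega^{\pm1}$ of any positive order are bounded uniformly
in $\omega$.

The first result says that the resolvent of a sample of generic shape grows
subexponentially with its size, also at energies inside the Bloch spectrum.
\begin{thm}\label{thm:1}
Assume (\ref{eq:hyp}, \ref{eq:cj}). Let $z$ lie outside the discrete set
$\sigma(P(0))$ and let $\gamma<\gamma'<1$. For all large $L$ we have, with
probability at least $1-L^{-2}$, that $z\notin\sigma(P_{L\Omega_\omega})$ and
\begin{equation}\label{eq:res}
\|(P_{L\Omega_\omega}-z)^{-1}\|\le\exp(L^{\gamma'})\,.
\end{equation}
\end{thm}
The second one identifies the two densities of states.
\begin{thm}\label{thm:2}
Assume (\ref{eq:hyp}, \ref{eq:cj}).
\begin{enumerate}
\item Almost surely we have, for all $\phi\in C_c(\C)$,
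\begin{equation}\label{eq:dos}
\lim_{\mathbb{N}\ni L\to\infty}\frac1{|L\Omega_\omega|}
\sum_{\lambda\in\sigma(P_{L\Omega_\omega})}\phi(\lambda)=\int\phi\,d\nu\,.
\end{equation}
\item Let $a$, $\beta\in\C^d$ and $v\in\C$ be constant, and let $\lambda_i$ be
the Dirichlet eigenvalues of $-\nabla\cdot a\nabla+\beta\cdot\nabla+v$ on
$\Omega_\omega$. Almost surely we have
\begin{equation}\label{eq:weyl}
\#\{i\mid\lambda_i\in r\Gamma\}=
\frac{|\Omega_\omega|}{(2\pi)^d}\,
\bigl|\{\xi\in\R^d\mid\xi\cdot a\xi\in\Gamma\}\bigr|\,r^{d/2}+o(r^{d/2})\,,
\quad(r\to\infty)
\end{equation}
for all bounded Borel sets $\Gamma\subset\C$ such that
$\{\xi\mid\xi\cdot a\xi\in\partial\Gamma\}$ has measure zero.
\end{enumerate}
\end{thm}
Since the $c_j$ may be multiplied by any small constant, the shapes for which
(\ref{eq:dos}), resp.\ (\ref{eq:weyl}), holds are $C^\infty$-dense.

The proofs rest on four statements about small singular values, which we
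collect in a lemma. Fix $z\ne0$ outside $\sigma(P(0))$ and
$0<\varepsilon\le1/d$. We set
\begin{equation*}
D=L\Omega_\omega\,,\qquad A=1-zK_D=(P_D-z)K_D\,.
\end{equation*}
For $0<\tau\le1/2$ let $E_\tau$ be the spectral subspace of $A^*A$ for the
interval $[0,\tau^2]$. Its dimension $N(\tau)$ is finite. With $f\in E_\tau$ we
associate an approximate eigenfunction and its derivative along the outer
normal $n$ of $\partial D$,
\begin{equation*}
u_f=K_Df\,,\qquad g_f=\partial_nu_f\,.
\end{equation*}
At size $L$ only the modes in $J=\{j\mid |m_j|\le L^{1+\varepsilon}\}$ will be
varied. If $c_j\omega_j$ is replaced by $c_j\omega_j+t_j$, ($t\in\R^J$), then
$D$ is replaced by its image under $x\mapsto x+Y_t(x)$, where
\begin{equation}\label{eq:Y}
Y_t(x)=L\sum_{j\in J}t_j\,e_j\bigl(\Phi_\omega^{-1}(x/L)\bigr)\,.
\end{equation}
The effect on $E_\tau$ is governed by the bilinear form
\begin{equation}\label{eq:H}
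\mathcal{H}_t(f,f')=\int_{\partial D}(Y_t\cdot n)(n\cdot an)\,g_fg_{f'}\,dS\,.
\end{equation}
\begin{lm}\label{mainlm}
There are positive constants $C,\kappa,\tau_*,p_0,p_1,p,L_0$, independent of
$\omega$, such that the following holds for $L\ge L_0$.
\begin{enumerate}
\item For $\tau\le\tau_*$,
\begin{equation*}
N(\tau)\le C\bigl(L^d\tau^\kappa+L^{(1+\varepsilon)(d-1)}\bigr)\,.
\end{equation*}
In particular $N(\tau)=O(L^d)$.
\item For $\tau\le L^{-p_0}$ and $f\in E_\tau$,
\begin{equation*}
\|g_f\|_{L^2(\partial D)}\ge L^{-p_0}\|f\|\,.
\end{equation*}
\item For $\tau\le L^{-p_0}$ there is a unit vector $y\in\R^J$ such that the
matrix of $\mathcal{H}_y$ in an orthonormal basis of $E_\tau$ has no singular
value below $L^{-p_1}$.
\item For $\tau\le\min(L^{-p},\min_{j\in J}c_j)$ and any real $\bar N\ge0$,
\begin{equation*}
\Prob\Bigl(N(\tau)\le\bar N\,,\ N(\tau L^{-2p})>\tfrac34\bar N\Bigr)\le L^{-3}\,.
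\end{equation*}
\end{enumerate}
\end{lm}
By (iv), no small singular value is left after $O(\log L)$ steps, which gives
Theorem~\ref{thm:1}. By (i), the number of very small singular values is
little more than the surface area. As none of them is exponentially small,
they do not affect the logarithm of the determinant to volume order. This
gives Theorem~\ref{thm:2}.

\section{A determinant}\label{section:3}
In what follows, constants may depend on $P$, $\Omega_0$, $(c_j)$, $z$ and
$\varepsilon$, but not on $L\ge1$ or $\omega$. The boundary of
$D=L\Omega_\omega$ is covered by charts of unit size with uniformly bounded
derivatives. Hence the trace and Sobolev inequalities on $D$ hold with uniform
constants, and so does elliptic regularity (\cite{Ag}, Section~9):
\begin{equation}\label{eq:reg}
\|K_Df\|_{H^{r+2}(D)}+\|K_D^*f\|_{H^{r+2}(D)}\le C_r\|f\|_{H^r(D)}\,,
\qquad(r=0,1,\ldots)\,.
\end{equation}
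The same is true of $K_\infty=P^{-1}$ on $\R^d$ and of $K_k=P(k)^{-1}$ on
$\T^d$, uniformly in $k\in\BZ$.

By a word $w(K)$ we mean a product of factors $K$ and $K^*$. A word of length
at least $d$ maps $L^2$ into $H^{2d}\subset L^\infty$. Thus $\chi w(K_D)$ has
Hilbert--Schmidt norm at most $C_w|S|^{1/2}$, if $\chi$ is the indicator
function of a set $S$. It follows that words $w(K_D)$ of length $r\ge2d$ have
trace norm at most $C^rL^d$. Let
\begin{equation*}
\mathcal{E}(\zeta)=(1-\zeta)\exp\Bigl(\sum_{r=1}^{2d-1}\frac{\zeta^r}r\Bigr)
=1+O(\zeta^{2d})
\end{equation*}
be the Weierstrass factor, and set
\begin{equation*}
B_D=\mathcal{E}(zK_D)\,,\qquad T_D=B_D^*B_D-1\,,\qquad F_D(z)=\det B_D\,.
\end{equation*}
Both $B_D-1$ and $T_D$ have norm $O(1)$ and trace norm $O(L^d)$, locally
uniformly in $z$. By the standard properties of Fredholm determinants
(\cite{Si}, Chapter~3), $F_D(z)=\prod_\lambda\mathcal{E}(z/\lambda)$ is entire
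and
\begin{equation}\label{eq:F}
F_D(0)=1\,,\qquad\log|F_D(z)|\le CL^d\,,\qquad
\frac1{2\pi}\Delta_z\log|F_D|=\sum_{\lambda\in\sigma(P_D)}\delta_\lambda\,.
\end{equation}
Moreover $|F_D(z)|=\prod_is_i(B_D)$, where $s_i(B_D)\ge0$ and the
$s_i(B_D)^2-1$ are the eigenvalues of $T_D$.

We define $B_k$, $T_k$ and $F_k$ likewise in terms of $K_k$. They have the same
properties, with $1$ in place of $L^d$. Singling out the smallest factor in
the product for $|F_k|$ gives $|F_k(z)|\,\|B_k^{-1}\|\le\exp(\|T_k\|_1/2)$. Since
$(P(k)-z)^{-1}=(1-zK_k)^{-1}K_k$, we obtain
\begin{equation}\label{eq:carl}
\|(P(k)-z)^{-1}\|_{H^{-1}\to L^2}\le C\,|F_k(z)|^{-1}\,.
\end{equation}
The map $k\mapsto K_k$ is real analytic on $\R^d$, with values in the bounded
operators $L^2\to H^2$ and hence in the Schatten class of order $2d$. So
$k\mapsto F_k(z)$ is real analytic. If $z\notin\sigma(P(0))$ it does not vanish
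identically, and the Weierstrass preparation theorem provides $\kappa>0$ with
\begin{equation}\label{eq:sub}
\bigl|\{k\in\BZ\mid|F_k(z)|\le\rho\}\bigr|\le C\rho^\kappa\,,\qquad(\rho>0)\,.
\end{equation}

If small singular values are cut off, the determinant has a thermodynamic
limit for every shape. That is, for all $\omega$, $z$ and $0<\eta<1$,
\begin{equation}\label{eq:cut}
\lim_{L\to\infty}L^{-d}\sum_i\log\max(s_i(B_D),\eta)
=|\Omega_\omega|\int_\BZ\sum_i\log\max(s_i(B_k),\eta)\,dk\,.
\end{equation}
To see this we first show that
\begin{equation}\label{eq:mom}
\lim_{L\to\infty}L^{-d}\tr w(K_D)=|\Omega_\omega|\int_\BZ\tr w(K_k)\,dk
\end{equation}
for words of length at least $2d$. Extend $K_D$ by zero to $L^2(\R^d)$, and let
\begin{equation*}
\theta(x)=\min\bigl(1,L^{-1/2}\dist(x,\R^d\setminus D)\bigr)\,.
\end{equation*}
For $u=K_Df$ and $\phi\in H^1(\R^d)$ we have $\theta\phi\in H_0^1(D)$ and
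\begin{equation*}
b_{\R^d}(\theta u,\phi)=\int\theta f\phi\,dx
+\int a\nabla\theta\cdot(u\nabla\phi-\phi\nabla u)\,dx\,.
\end{equation*}
Hence $\theta K_D=K_\infty\theta+O(L^{-1/2})$ in operator norm. The same argument
applies with $K_\infty$ in place of $K_D$, and to the adjoints, which belong to
the coefficients $\bar a$, $\bar V$. By induction,
$\theta(w(K_D)-w(K_\infty))=O(L^{-1/2})$ for any word. Now let $\chi$ be the
indicator function of a unit cell on which $\theta=1$. If $w$ has length at
least $d$, then $\chi(w(K_D)-w(K_\infty))$ is also bounded as a map into
$H^{2d}$ of that cell. By interpolation it tends to zero as a map into
$L^\infty$, and thus in Hilbert--Schmidt norm, uniformly in the cell. Splitting
a word of length at least $2d$ into two such words, we conclude that
\begin{equation*}
\tr\chi w(K_D)\chi=\tr\chi w(K_\infty)\chi+o(1)=\int_\BZ\tr w(K_k)\,dk+o(1)\,.
\end{equation*}
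There are $O(L^{d-1/2})$ other cells meeting $D$, and each contributes $O(1)$
to the trace. This proves (\ref{eq:mom}).

Since $\mathcal{E}$ is entire, (\ref{eq:mom}) extends by dominated convergence
from words to the powers $T^r$, ($r\ge1$). By polynomial approximation and
$|\tr T\psi(T)|\le\|T\|_1\|\psi(T)\|$ it extends further to $T\psi(T)$ with
$\psi$ continuous. The choice $t\psi(t)=\frac12\log\max(1+t,\eta^2)$ is
(\ref{eq:cut}).\\

\noindent{\bf Remark.} Theorem~\ref{thm:2} does not hold for every shape. The
following example uses the same mechanism as \cite{Se}. Let $D$ be the unit
disc and
\begin{equation*}
P=-\Delta-\mu(\partial_1+\I\partial_2)^2+1\,,\qquad(\mu\in\C,\ |\mu|<1)\,,
\end{equation*}
which satisfies (\ref{eq:hyp}). Rotations of the disc change the phase of $\mu$
and leave $F_D(z)$ invariant. Being holomorphic in $\mu$, the determinant is
independent of it. The eigenvalues are therefore those for $\mu=0$, and in
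particular real. Yet for $\mu\ne0$ the symbol
$\xi\cdot a\xi=|\xi|^2+\mu(\xi_1+\I\xi_2)^2$ is non-real for almost all $\xi$. By
(\ref{eq:weyl}), the real eigenvalues have density zero after almost any
deformation (\ref{eq:shape}) of the disc, however small.

\section{Proofs}\label{section:4}
We first derive the theorems from Lemma~\ref{mainlm}. Measurability poses no
problem: By (\ref{eq:AY}) below, $K_D$ depends norm continuously on $\omega$,
up to unitary equivalence.\\

\noindent
{\bf Proof of Theorem~\ref{thm:1}.} The case $z=0$ is trivial. Otherwise choose
$\varepsilon$ so that $\gamma(1+\varepsilon)<\gamma'$, and let
\begin{equation*}
\tau_r=L^{-2pr}\min(L^{-p},\min_{j\in J}c_j)\,,\qquad
\bar N_r=(3/4)^r\,C_0L^d\,,\qquad(r=0,1,\ldots)\,.
\end{equation*}
By part (i) of the lemma we may fix $C_0$ so that $N(\tau_0)\le\bar N_0$ for all
$\omega$. By part (iv) and induction, $\Prob(N(\tau_r)>\bar N_r)\le rL^{-3}$. We
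take $r=O(\log L)$ such that $\bar N_r<1$. Then $N(\tau_r)=0$ with probability
at least $1-L^{-2}$. In that event $A$, which has index zero, is invertible, and
by (\ref{eq:cj})
\begin{equation*}
\log\|A^{-1}\|\le-\log\tau_r\le C\bigl(L^{\gamma(1+\varepsilon)}+(\log L)^2\bigr)\,.
\end{equation*}
The claim follows from $(P_D-z)^{-1}=K_DA^{-1}$.\hfill$\blacksquare$\\

\noindent
{\bf Proof of Theorem~\ref{thm:2}.}
i) Let
\begin{equation*}
U_L(z)=L^{-d}\log|F_D(z)|\,,\qquad
U(z)=|\Omega_\omega|\int_\BZ\log|F_k(z)|\,dk\,.
\end{equation*}
Fix $z\notin\sigma(P(0))\cup\{0\}$ and $\gamma'\in(\gamma,1)$, and this time
choose $\varepsilon$ so that $\gamma'+\varepsilon(d-1)<1$. By the
Borel--Cantelli lemma, (\ref{eq:res}) holds almost surely for all large
$L\in\mathbb{N}$. We have $A^{-1}=1+z(P_D-z)^{-1}$, and $B_D=GA$ with
$\|G^{\pm1}\|\le C$. Hence all $s_i(B_D)$ exceed
$s_*=C^{-1}\exp(-L^{\gamma'})$, and at most $N(Ct)$ of them lie in $[0,t]$. Let
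$U_L^\eta(z)$ be the expression under the limit in (\ref{eq:cut}). For small
$\eta$ and large $L$, Lemma~\ref{mainlm}(i) yields
\begin{equation*}
0\le U_L^\eta(z)-U_L(z)\le L^{-d}\int_{s_*}^\eta N(Ct)\,\frac{dt}t
\le C\eta^\kappa+CL^{\gamma'+\varepsilon(d-1)-1}\,.
\end{equation*}
We let $L\to\infty$ and then $\eta\to0$. The r.h.s.\ of (\ref{eq:cut}) tends to
$U(z)$ by monotone convergence, and so $U_L(z)\to U(z)$ almost surely.

By Fubini's theorem we have, for almost every $\omega$, that $U_L\to U$ almost
everywhere in $\C$. By (\ref{eq:F}) the $U_L$ are subharmonic, locally
uniformly bounded above, and vanish at $z=0$. Such a sequence is relatively
compact in $L^1_{\mathrm{loc}}(\C)$ (\cite{Ho}, Theorem~4.1.9), whence
$U_L\to U$ in that space. For the same reason the functions $\log|F_k|$,
($k\in\BZ$), are bounded in $L^1_{\mathrm{loc}}$, so that the Laplacian may be
taken under the integral defining $U$. Thus
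\begin{equation*}
L^{-d}\sum_{\lambda\in\sigma(P_D)}\delta_\lambda=\frac1{2\pi}\Delta_zU_L
\longrightarrow\frac1{2\pi}\Delta_zU=|\Omega_\omega|\,\nu
\end{equation*}
as distributions. For positive measures this implies (\ref{eq:dos}).\\

\noindent
ii) Conjugation by the function $\exp(x\cdot a^{-1}\beta/2)$ removes the first
order term. Hence $\lambda_i=\lambda_i^0+v'$, where $v'$ is a constant and the
$\lambda_i^0$ belong to $-\nabla\cdot a\nabla$. The operator
$P=-\nabla\cdot a\nabla+1$ has the eigenvalues $1+L^{-2}\lambda_i^0$ on
$L\Omega_\omega$, and $P(k)$ has the eigenvalues $1+\xi\cdot a\xi$,
($\xi\in k+2\pi\Z^d$). So by (i) the measures
$L^{-d}\sum_i\delta_{\lambda_i^0/L^2}$ converge vaguely to the image of
$(2\pi)^{-d}|\Omega_\omega|\,d\xi$ under $\xi\mapsto\xi\cdot a\xi$. For
$L=\lceil\sqrt r\,\rceil$ the affine maps $\zeta\mapsto(L^2\zeta+v')/r$ tend to
the identity. Therefore $r^{-d/2}\sum_i\delta_{\lambda_i/r}$ has the same vague
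limit, which is (\ref{eq:weyl}).\hfill$\blacksquare$\\

The proof of Lemma~\ref{mainlm} uses periodicity through the following
statement, which limits the number of approximate solutions of compact
support. For constant coefficients and $\dim W=1$ it is akin to the classical
inequality of Malgrange and H\"ormander.
\begin{lm}\label{lm:prlm}
Let $z\notin\sigma(P(0))$ and let $\kappa$ be as in (\ref{eq:sub}). Let
$W\subset H^1(\R^d)$ be a space of functions supported in a fixed ball of
radius $R\ge1$. If, for some $0<\rho\le1$,
\begin{equation*}
\|(P-z)u\|_{H^{-1}(\R^d)}\le\rho\|u\|\,,\qquad(u\in W)\,,
\end{equation*}
then $\dim W\le CR^d\rho^\kappa$.
\end{lm}
\noindent
{\bf Proof.} The Bloch transform
$\hat u(k)(x)=\sum_{m\in\Z^d}\ep{-\I k\cdot(x+m)}u(x+m)$ is unitary from
$L^2(\R^d)$ onto $L^2(\BZ,L^2(\T^d))$. It is an isomorphism of the
corresponding spaces with $H^{\pm1}$ in place of $L^2$ in the variable $x$, and
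it turns $P$ into $P(k)$. Let $u_1,\ldots,u_N\in W$ be orthonormal in $L^2$.
Coercivity gives
\begin{equation*}
c\|u_i\|_{H^1}^2\le\rho\|u_i\|_{H^1}+|z|\,,
\end{equation*}
so that $\|u_i\|_{H^1}\le C$. Let $\Pi$ be the projection in $L^2(\T^d)$ onto the
plane waves $\ep{2\pi\I m\cdot x}$ with $|m|\le m_0$. For a large enough
constant $m_0$,
\begin{equation*}
\int_\BZ\|(1-\Pi)\hat u_i(k)\|^2dk\le\frac14\,.
\end{equation*}
Let $S=\{k\in\BZ\mid|F_k(z)|\le C_1\rho\}$. For a large enough constant $C_1$,
the hypothesis and (\ref{eq:carl}) imply
\begin{equation*}
\int_{\BZ\setminus S}\|\hat u_i(k)\|^2dk\le\frac14\,.
\end{equation*}
Together, these give $\int_S\|\Pi\hat u_i(k)\|^2dk\ge1/2$. On the other hand, the
$m$-th Fourier coefficient of $\hat u_i(k)$ is the inner product of $u_i$ with
the restriction of $\ep{\I(k+2\pi m)\cdot x}$ to the ball. By Bessel's
inequality, $\sum_i\|\Pi\hat u_i(k)\|^2\le CR^d$ for each $k$. Hence
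$N/2\le CR^d|S|$, and (\ref{eq:sub}) completes the proof.
\hfill$\blacksquare$\\

\noindent
{\bf Proof of Lemma~\ref{mainlm}.} We start with three estimates for
$f\in E_\tau$, ($\tau\le1/2$). The operator
\begin{equation*}
1-A^*A=zK_D+\bar zK_D^*-|z|^2K_D^*K_D
\end{equation*}
leaves $E_\tau$ invariant and is bounded below by $3/4$ there. Thus
$f=(1-A^*A)^rf_r$ with $\|f_r\|\le(4/3)^r\|f\|$, and (\ref{eq:reg}) gives
$\|f\|_{H^{2r}}\le C_r\|f\|$ for all $r$. In particular
$u_f\in C^\infty(\overline D)$ and, for all multi-indices $\beta$,
\begin{equation}\label{eq:smooth}
\sup_D|\partial^\beta u_f|\le C_\beta\|f\|\,.
\end{equation}
Next, $zu_f=f-Af$ implies
\begin{equation}\label{eq:low}
\|u_f\|\ge\|f\|/(2|z|)\,.
\end{equation}
Finally we extend $u_f$ by zero to $\R^d$. We have $(P-z)u_f=Af$ in $D$ and
$\nabla u_f=g_fn$ on $\partial D$. So Green's formula reads
\begin{equation*}
b_{\R^d}(u_f,\phi)-z\int u_f\phi\,dx=\int_D(Af)\phi\,dx
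+\int_{\partial D}(n\cdot an)g_f\phi\,dS
\end{equation*}
for $\phi\in H^1(\R^d)$, and the trace inequality gives
\begin{equation}\label{eq:ext}
\|(P-z)u_f\|_{H^{-1}(\R^d)}\le C\bigl(\tau\|f\|+\|g_f\|_{L^2(\partial D)}\bigr)\,.
\end{equation}

\noindent
i) Choose $O(L^{(1+\varepsilon)(d-1)})$ points on $\partial D$ which are
$L^{-\varepsilon}$-dense in its intrinsic metric. Let $E'\subset E_\tau$ consist
of those $f$ for which $g_f$ and its tangential derivatives of order less than
$r$ vanish at all these points. The codimension of $E'$ is at most
$C_rL^{(1+\varepsilon)(d-1)}$. For $f\in E'$, Taylor's formula and
(\ref{eq:smooth}) give
\begin{equation*}
\|g_f\|_{L^2(\partial D)}\le C_rL^{(d-1)/2-\varepsilon r}\|f\|\le L^{-d/\kappa}\|f\|\,,
\end{equation*}
provided that first $r$ and then $L_0$ are chosen large. By (\ref{eq:low},
\ref{eq:ext}), Lemma~\ref{lm:prlm} applies to $W=K_DE'$ with $R=CL$ and
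$\rho=C(\tau+L^{-d/\kappa})$. Here $\rho\le1$ if $\tau_*$ is small and $L_0$
large. The result is $\dim E'\le C(L^d\tau^\kappa+1)$.\\

\noindent
ii) Let $p_0=(d+1)/\kappa$. If the inequality failed for some $f$,
Lemma~\ref{lm:prlm} would apply to $W=\C u_f$ with $\rho=CL^{-p_0}$. It would
give $1\le CL^{-1}$, which is false for large $L$.\\

\noindent
iii) Let $f_1,\ldots,f_N$ be an orthonormal basis of $E_\tau$. We may assume
$N\ge1$, and $N=O(L^d)$ by (i). By (ii) the $g_{f_i}$ are linearly independent.
Choose $x_1,\ldots,x_N\in\partial D$ so that the matrix
$G=(g_{f_i}(x_l))_{l,i}$ maximizes $|\det G|$. The maximum is positive, and
Cramer's rule gives
\begin{equation*}
\sup_{\partial D}|g_f|\le\sum_{l=1}^N|g_f(x_l)|\,,\qquad(f\in E_\tau)\,.
\end{equation*}
So by (ii) the singular values of $G$ are at least
$L^{-p_0}(N|\partial D|)^{-1/2}$. Consider the bilinear form
\begin{equation}\label{eq:pts}
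\sum_{l=1}^Nh(x_l)\,,\qquad h=(n\cdot an)g_fg_{f'}\,.
\end{equation}
Its matrix is $G^T\operatorname{diag}((n\cdot an)(x_l))\,G$. Since
$|n\cdot an|\ge c$, its singular values are at least $L^{-p'}$ for some
constant $p'$.

It remains to imitate the point masses by a displacement of the boundary. We
claim that, given $q>0$ and $x_*\in\partial D$, there is $t\in\R^J$ with
\begin{equation}\label{eq:delta}
|t|\le C_q\,,\qquad
\Bigl|\int_{\partial D}(Y_t\cdot n)h\,dS-h(x_*)\Bigr|\le C_qL^{-q}
\end{equation}
for all $h$ as in (\ref{eq:pts}) with $\|f\|=\|f'\|=1$. Granting this, take
$q=p'+d+1$ and add the vectors $t$ belonging to $x_1,\ldots,x_N$. Their sum $t$
has length $O(L^d)$, and $\mathcal{H}_t$ differs in norm from (\ref{eq:pts}) by
at most $L^{-p'}/2$. Thus $t\ne0$, and $y=t/|t|$ has the required property
with $p_1=p'+d+1$.

To prove (\ref{eq:delta}) we substitute $x=L\Phi_\omega(\zeta)$. With
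$X=\sum_{j\in J}t_je_j$ and $\tilde h=h\circ(L\Phi_\omega)$,
\begin{equation}\label{eq:pull}
\int_{\partial D}(Y_t\cdot n)h\,dS
=L^d\int_{\partial\Omega_0}(X\cdot\tilde n)\tilde h\,dS\,.
\end{equation}
Here $\tilde n(\zeta)$ is the normal of $\partial\Omega_\omega$ at
$\Phi_\omega(\zeta)$, times the surface Jacobian of $\Phi_\omega$. It is real,
bounded away from zero and has bounded derivatives. By (\ref{eq:smooth}) the
derivatives of $\tilde h$ of order $r$ are $O(L^r)$. Let
$\sigma=L^{-1-\varepsilon/2}$, fix an integer $r\ge2q/\varepsilon$, and let
$\varphi\in C_c^\infty(\R^{d-1})$ be real, with integral $1$ and vanishing moments
of orders $1,\ldots,r-1$. We use local coordinates $\zeta'$ on $\partial\Omega_0$,
taken from a fixed finite atlas and translated so that $\zeta'=0$ corresponds
to $x_*$. Define a vector field $X_0$ along $\partial\Omega_0$, parallel to
$\tilde n$, by
\begin{equation*}
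L^d(X_0\cdot\tilde n)\,dS=\sigma^{1-d}\varphi(\zeta'/\sigma)\,d\zeta'\,.
\end{equation*}
For $X=X_0$ the r.h.s.\ of (\ref{eq:pull}) equals
$h(x_*)+O((\sigma L)^r)=h(x_*)+O(L^{-q})$, by Taylor's formula. Using a fixed
tubular neighborhood and a fixed cutoff, we extend $X_0$ to a smooth field
supported in $(0,\ell)^d$. Since $L^{-d}\sigma^{1-d}\le1$, its derivatives of any
order $s\ge0$ are $O(\sigma^{-s})$. Its Fourier coefficients, given by
$X_0=\sum_jt_je_j$, therefore satisfy
\begin{equation*}
\sum_jt_j^2\le C\,,\qquad|t_j|\le C_s(1+\sigma|m_j|)^{-s}\,.
\end{equation*}
For $j\notin J$ we have $\sigma|m_j|>L^{\varepsilon/2}$. Dropping these terms thus
changes $X_0$ uniformly by less than any power of $1/L$, and (\ref{eq:delta})
follows.\\

\noindent
iv) Set $\alpha=L^{-p}$ and $\delta=\tau\alpha$. We write $X\lesssim X'$ if
$X\le L^CX'$ with $C$ independent of $p$ and $\tau$. The exponent $p\ge p_0$ will
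be chosen large compared with the finitely many such $C$.

We condition on the $\omega_j$ with $j\notin J$. The vector
$(c_j\omega_j)_{j\in J}$ is uniformly distributed in $\prod_{j\in J}[-c_j,c_j]$.
Since $\delta\le c_j$, this set can be partitioned into boxes with sides between
$\delta$ and $2\delta$. Let $Q$ be one of the boxes which contain a point with
$N(\tau)\le\bar N$. From now on $D$, $A$, $E_\tau$ and $N=N(\tau)$ refer to that
point, which we take as the origin of the coordinates $t\in Q$. Call $t$ bad if
the corresponding domain has $N(\tau\alpha^2)>3N/4$. It suffices to show that
the bad points fill a fraction at most $L^{-3}$ of $Q$.

By (\ref{eq:Y}) we have $\|Y_t\|_{C^2}\lesssim|t|$, and $|t|\lesssim\delta$ on $Q$.
According to (\ref{eq:AY}, \ref{eq:had}) in the Appendix, the operator $1-zK$ of
the displaced domain is unitarily equivalent to an operator on $L^2(D)$ of the
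form
\begin{equation}\label{eq:At}
A_t=A+A_t'+R_t\,,\qquad\|A_t'\|\lesssim\delta\,,\quad\|R_t\|\lesssim\delta^2\,,
\qquad(t\in Q)\,.
\end{equation}
Here $A'_t$ is linear in $t\in\R^J$ and, for unit vectors $f,f'\in E_\tau$,
\begin{equation}\label{eq:first}
\Bigl|\int_Df'A_t'f\,dx+z\mathcal{H}_t(f,f')\Bigr|\lesssim\tau|t|\,.
\end{equation}
Let $M(t)=M(0)+M'(t)$ be the matrix of the bilinear form
$\int f'(A+A_t')f\,dx$ in an orthonormal basis of $E_\tau$. For large $p$ we have
$\|M(t)\|\le2\tau$ on $Q$.

Reciprocity enters through $A^*f=\overline{A\bar f}$. It implies that the
spectral subspace of $AA^*$ for $[0,\tau^2]$ is the complex conjugate
$\overline{E_\tau}$, so that $AE_\tau\subset\overline{E_\tau}$. Hence
\begin{equation}\label{eq:orth}
\int_Df'Af_2\,dx=\int_Df_2Af'\,dx=0\,,\qquad(f'\in E_\tau,\ f_2\perp E_\tau)\,.
\end{equation}

Let $t$ be bad. There is then a space $W$ of dimension larger than $3N/4$ on
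which $\|A_tf\|\le\tau\alpha^2\|f\|$. We decompose $f\in W$ as $f=f_1+f_2$, with
$f_1\in E_\tau$ and $f_2\perp E_\tau$. By (\ref{eq:At}),
\begin{equation*}
\tau\|f_2\|\le\|Af\|\lesssim\delta\|f\|\,,\qquad\text{i.e.,}\qquad
\|f_2\|\lesssim\alpha\|f\|\,.
\end{equation*}
For large $p$ this gives $\|f_1\|\ge\|f\|/2$, so that $f\mapsto f_1$ is injective
on $W$. In particular there are no bad points if $N=0$. Let $N\ge1$. For a unit
vector $f'\in E_\tau$ we find by (\ref{eq:orth})
\begin{align*}
\Bigl|\int_Df'(A+A_t')f_1\,dx\Bigr|
&=\Bigl|\int_Df'\bigl(A_tf-A_t'f_2-R_tf\bigr)dx\Bigr|\\
&\lesssim(\tau\alpha^2+\delta\alpha+\delta^2)\|f\|\lesssim\tau\alpha^2\|f_1\|\,.
\end{align*}
Thus more than $3N/4$ singular values of $M(t)$ are $\lesssim\tau\alpha^2$, while
all of them are at most $2\tau$. We conclude that
\begin{equation}\label{eq:bad}
|\det M(t)|^{1/N}\lesssim\tau\alpha^{3/2}=\delta\alpha^{1/2}\,,\qquad
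(t\text{ bad})\,.
\end{equation}

Let $y$ be the vector from (iii). By (\ref{eq:first}) and $\tau\le L^{-p}$, the
singular values of $M'(y)$ are at least $|z|L^{-p_1}/2$ if $p$ is large. On any
line parallel to $y$ we have
\begin{equation*}
\det M(t+sy)=\det M'(y)\cdot\pi_t(s)\,,
\end{equation*}
where $\pi_t$ is a monic polynomial of degree $N$. By (\ref{eq:bad}),
$|\pi_t(s)|^{1/N}\lesssim\delta\alpha^{1/2}$ whenever $t+sy\in Q$ is bad. Cartan's
lemma (\cite{Le}, Chapter~I) states that the set where a monic polynomial of
degree $N$ has modulus at most $\eta^N$ is covered by discs whose radii add up
to at most $2\mathrm{e}\eta$. So the bad points on the line have measure
$\lesssim\delta\alpha^{1/2}$. The projection of $Q$ along $y$ has volume at most
$\sum_j|y_j||Q|/\delta\le|J|^{1/2}|Q|/\delta$, and $|J|\lesssim1$. By Fubini's
theorem the fraction of bad points is $\lesssim\alpha^{1/2}=L^{-p/2}$. It is
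therefore at most $L^{-3}$ for large $p$.\hfill$\blacksquare$

\appendix

\section{Variation of the domain}
Let $D=L\Omega_\omega$ and let $Y$ be a smooth, real vector field on $\R^d$ with
$\|Y\|_{C^2}$ small. Set $\Psi(x)=x+Y(x)$, and define the unitary map
$\mathcal{U}_Y:L^2(D)\to L^2(\Psi(D))$ by
\begin{equation*}
(\mathcal{U}_Yu)\circ\Psi=(\det\nabla\Psi)^{-1/2}u\,.
\end{equation*}
Then
\begin{equation}\label{eq:AY}
\mathcal{U}_Y^{-1}(1-zK_{\Psi(D)})\,\mathcal{U}_Y=A+A_Y'+O(\|Y\|_{C^2}^2)\,,
\end{equation}
where $A_Y'$ is linear in $Y$ and has norm $O(\|Y\|_{C^2})$. For unit vectors
$f,f'\in E_\tau$, ($\tau\le1/2$), it satisfies
\begin{equation}\label{eq:had}
\int_Df'A_Y'f\,dx=-z\int_{\partial D}(Y\cdot n)(n\cdot an)g_fg_{f'}\,dS
+O(\tau\|Y\|_{C^1})\,.
\end{equation}
For exact eigenfunctions this is Hadamard's formula. We include the derivation
because we need approximate ones, and constants independent of $D$.\\

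\noindent
{\bf Proof.} The map $\mathcal{U}_Y$ takes $H_0^1(D)$ onto $H_0^1(\Psi(D))$ and
preserves the pairing $\int uv\,dx$. So
$\mathcal{U}_Y^{-1}K_{\Psi(D)}\mathcal{U}_Y$ is obtained by inverting the operator
$H_0^1(D)\to H^{-1}(D)$ associated with the form
\begin{equation*}
b_Y(u,v)=b_{\Psi(D)}(\mathcal{U}_Yu,\mathcal{U}_Yv)\,.
\end{equation*}
After the change of variables, the coefficients of $b_Y$ are smooth functions
of $a(x+Y)$, $V(x+Y)$ and the first two derivatives of $Y$. Taylor's formula
thus gives $b_Y=b_D+b_Y'+O(\|Y\|_{C^2}^2)$ as bounded forms on $H_0^1(D)$, with
$b_Y'$ linear in $Y$ and of norm $O(\|Y\|_{C^2})$. By coercivity and the Neumann
series we obtain (\ref{eq:AY}) and, as $b_D$ is symmetric,
\begin{equation*}
\int_Df'A_Y'f\,dx=z\,b_Y'(u,v)\,,\qquad(u=K_Df,\ v=K_Df')\,.
\end{equation*}

For $f,f'\in E_\tau$ the functions $u,v$ are smooth on $\overline D$ by
(\ref{eq:smooth}). The derivative of $\mathcal{U}_{sY}u$ at $s=0$ is
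\begin{equation*}
\dot u=-Y\cdot\nabla u-\tfrac12(\nabla\cdot Y)u\,,
\end{equation*}
which equals $-(Y\cdot n)g_f$ on $\partial D$; similarly for $v$. Let $I$ be the
boundary integral in (\ref{eq:had}). Differentiating both the integrand and
the domain of integration in $b_{sY}(u,v)$ gives
\begin{equation*}
b_Y'(u,v)=b_D(\dot u,v)+b_D(u,\dot v)+I\,.
\end{equation*}
By Green's formula, $b_D(\dot u,v)=\int_D\dot u\,Pv\,dx-I$, and likewise with $u$
and $v$ interchanged. Since the pairing is preserved and $uv$ vanishes on
$\partial D$, we also have $\int_D(\dot uv+u\dot v)\,dx=0$. Therefore
\begin{equation*}
b_Y'(u,v)=-I+\int_D\bigl(\dot u\,(P-z)v+\dot v\,(P-z)u\bigr)dx\,.
\end{equation*}
Here $(P-z)u=Af$ and $(P-z)v=Af'$ have norm at most $\tau$, while
$\|\dot u\|,\|\dot v\|\le C\|Y\|_{C^1}$. This proves (\ref{eq:had}).
\hfill$\blacksquare$

\end{document}
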